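\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\pr}{pr}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\tO}{\widetilde O}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Non-commutative optimization beyond the weight margin:\\ long geodesic steps and arithmetic barriers}
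\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the norm minimization, scaling and moment polytope problems for reductive group actions, in the framework of B\"urgisser, Franks, Garg, Oliveira, Walter and Wigderson. The best general iteration bounds so far are linear in the distance $D$ to an approximate minimizer. This distance is governed by the inverse weight margin $1/\gamma$ and can be exponential.

We give an algorithm that takes geodesic steps of exponential length. Up to polynomial factors it uses $\sqrt D$ unit-cost real operations. This yields $\gamma^{-1/2}$ for norm minimization and $\eps^{-1/2}$ for scaling. If the entries of the target spectrum are separated by inverse polynomial gaps, the margin disappears: for every representation, the number of operations is polynomial in the input size and $\log(1/\eps)$.

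We then ask whether the margin can be removed in general on a Turing machine. For one fixed family of actions, we show that the capacity encodes the absolute value of an arbitrary arithmetic circuit. Hence null cone membership is at least as hard as polynomial identity testing, and the capacity cannot be approximated in polynomial time unless $\mathrm{PosSLP}\in\mathrm P$.
\end{abstract}

\section{Introduction}

\subsection{High-level overview}
Let a reductive group $G\subseteq\GL(n)$ act linearly on $V=\CC^m$. The \emph{capacity} of $v\in V$ is $\capa(v)=\inf_g\norm{gv}$. The function $\log\norm{gv}$ is geodesically convex, and its gradient is the \emph{moment map} $\mu(gv)$. B\"urgisser, Franks, Garg, Oliveira, Walter and Wigderson~\cite{BFG19} gave first and second order methods that minimize it for every such action.

Those methods take short steps, so they pay for the whole distance to the optimum. In Euclidean space one avoids this cost by cutting planes or interior points. In negative curvature, an error in the direction of a step grows exponentially with its length. We show that the algebraic structure of the problem lets one correct this error by Newton's method. A step of length $L$ then costs only about $\log L$ iterations.

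The result one would most like is a polynomial time algorithm for all actions. We show that, in the bit model, it would decide the sign of integers given by arithmetic circuits.

\subsection{Computational problems and state of the art}
Let $\norm v=1$. \emph{Norm minimization} asks for $g$ with $\log\norm{gv}\le\log\capa(v)+\eps$. \emph{Scaling} asks for $g$ with $\norm{\mu(gv)}\le\eps$. \emph{Null cone membership} asks whether $\capa(v)=0$. For a product of general linear groups, \emph{$p$-scaling} asks for $g$ with $\norm{\spec\mu(gv)-p}\le\eps$. The targets $p$ that can be approached in this way form the \emph{moment polytope} $\Delta(v)$.

Let $C\ge1$ bound $-\log\capa(v)$. For $p$-scaling, let it bound $-\log\capa_p(v)$, where $\capa_p$ is the $p$-capacity recalled in Section~\ref{sec:objective}. The \emph{weight margin} is the least distance from the origin to a convex hull of weights that misses the origin. We write $\gamma$ for the minimum of this number and $1$.

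Up to polynomial factors, the first order method of~\cite{BFG19} solves scaling and $p$-scaling in $C/\eps^2$ iterations. Their second order method solves norm minimization in $C/\gamma$ iterations, with polylogarithmic dependence on $1/\eps$. The interior-point method of Hirai, Nieuwboer and Walter~\cite{HNW23} has a comparable guarantee. Both bounds are really linear in the distance $D$ to an approximate minimizer. For scaling, one can regularize so that $D$ is about $C/\eps$. Recent first order methods~\cite{HS24,DSW26} treat more general problems over moment polytopes, at a cost polynomial in $1/\eps$.

Polynomial dependence on $\log(1/\eps)$ is known in special cases, notably for commutative groups~\cite{SV19,BLNW20} and for actions of large margin such as operator scaling~\cite{AGLOW18}. For $3$-tensors, Franks and Reichenbach~\cite{FR21} showed that both $1/\gamma$ and $D$ can be exponential. Negative curvature also obstructs black-box acceleration~\cite{HM21,CB22} and good self-concordant barriers~\cite{CNW26}. We refer to~\cite{BSTW26} for recent upper bounds on the complexity of null cone membership.

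\subsection{Algorithmic results}
We count \emph{operations}. These are arithmetic and comparisons of real numbers, logarithms, matrix exponentials and spectral decompositions of Hermitian matrices, each at unit cost. The representation is given by its Lie algebra action in an orthonormal basis. Let $N\ge1$ bound the norms of the weights, up to a factor $\sqrt2$. The notation $\tO$ hides a factor polynomial in $n,m,N$ and in the logarithms of $C$, $D$, $1/\gamma$ and $1/\eps$. Throughout, $0<\eps<1/2$.

\begin{thm}[Scaling and norm minimization]\label{thm:zero}
Let $G$ be connected and reductive, and let $v$ be a unit vector with $\capa(v)\ge e^{-C}$.
\begin{enumerate}
\item The scaling problem can be solved with $\tO(\sqrt{C/\eps})$ operations.
\item Given $D\ge1$ such that some $\eps/2$-approximate minimizer lies within distance $D$ of the identity, norm minimization can be solved with $\tO(\sqrt D)$ operations. In all cases $\tO(\sqrt{C/\gamma})$ operations suffice.
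\end{enumerate}
\end{thm}

Since $\norm{\mu(gv)}<\gamma$ certifies $\capa(v)>0$~\cite[\S3.4]{BFG19}, the same bound $\tO(\sqrt{C/\gamma})$ holds for distinguishing $\capa(v)=0$ from $\capa(v)\ge e^{-C}$.

Now let $G=\GL(n_1)\times\dots\times\GL(n_k)$, so that a target $p$ consists of $k$ nonincreasing vectors. Let $\delta(p)$ be the minimum of $1$ and all differences between consecutive entries of these vectors.

\begin{thm}[$p$-scaling]\label{thm:p}
If $v$ is a unit vector with $\capa_p(v)\ge e^{-C}$, then the $p$-scaling problem can be solved with
\[
\tO\left(\sqrt{\frac{C}{\eps+\delta(p)}}\right)
\]
operations. This bound does not involve the weight margin.
\end{thm}

If $\delta(p)$ is at least inverse polynomial, the dependence on $1/\eps$ is thus polylogarithmic, with no further assumption on the representation or on $v$. This applies, for instance, to tensor scaling with nondegenerate marginals. For a torus, $\delta(p)=1$, and we recover a polynomial bound in the commutative case.

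For the next statement we use the input format of~\cite[\S1.6]{BFG19}: a homogeneous polynomial representation of $\GL(n)$ in a Gelfand--Tsetlin basis, a Gaussian integer vector $v$, and a rational point $p$.

\begin{cor}[Moment polytope membership]\label{cor:membership}
If $\delta(p)>0$, a randomized algorithm decides whether $p\in\Delta(v)$ with $\delta(p)^{-1/2}\,L^{O(1)}$ operations, where $L$ is the bit length of the input.
\end{cor}

\begin{table}[ht]
\centering
\begin{tabular}{@{}lll@{}}
\toprule
Problem & Iterations in \cite{BFG19} & Operations here\\
\midrule
Scaling & $C/\eps^2$ & $\sqrt{C/\eps}$\\
Norm minimization & $C/\gamma$ & $\sqrt{C/\gamma}$\\
$p$-scaling & $C/\eps^2$ & $\sqrt{C/(\eps+\delta(p))}$\\
Membership, for $\delta(p)\ge L^{-O(1)}$ & exponential & polynomial\\
\bottomrule
\end{tabular}
\caption{Guarantees, up to polynomial and polylogarithmic factors.}
\end{table}

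These results have two limitations. The hidden polynomials are larger than those of~\cite{BFG19}, and we need the representation explicitly instead of through an oracle. Also, our numbers can have exponentially many bits, so we claim no improvement in bit complexity.

\subsection{Hardness results}
A \emph{straight-line program} computes an integer $q$ from the constant $1$ using $+,-,\times$. Testing $q=0$ is equivalent to identity testing for general arithmetic circuits over $\mathbb Z$ (PIT). Testing $q>0$ is the problem PosSLP, whose best known upper bound is the counting hierarchy~\cite{ABKM09}. See~\cite{BJ24} for evidence that PosSLP is hard.

Let $\GL(n)$, or equivalently $\SL(n)$, act on tuples of $n^2\times n^2$ matrices by
\begin{equation}\label{eq:action}
g\cdot(X_k)_k=\bigl((g\otimes g)X_k(g\otimes g)^{-1}\bigr)_k .
\end{equation}
With $g$ in place of $g\otimes g$, this is simultaneous conjugation, whose null cone problem is in P~\cite{FS13}.

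\begin{thm}[Capacities compute circuits]\label{thm:circuit}
From a straight-line program with $s$ gates and output $q$, one can compute in polynomial time a tuple $X$ of matrices with entries in $\{0,\pm1\}$, and positive integers $y_1,\dots,y_{s+1}$ with sum $Y\le2^s$, such that for the action~\eqref{eq:action}
\[
\capa(X)^2=Y\Bigl(q^2\Big/\prod_k y_k^{y_k}\Bigr)^{1/Y}.
\]
\end{thm}

\begin{cor}[Barriers in the bit model]\label{cor:hard}
Consider the action~\eqref{eq:action}.
\begin{enumerate}
\item PIT reduces to null cone membership in polynomial time. If null cone membership is in $\mathrm{NP}$, then $\mathrm{NEXP}\not\subseteq\mathrm{P/poly}$ or the permanent has no arithmetic circuits of polynomial size.
\item If a Turing machine can approximate $\log\capa(X)$ to within $\eps$, for $\capa(X)>0$, in time polynomial in the input length and $\log(1/\eps)$, then $\mathrm{PosSLP}\in\mathrm P$.
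\end{enumerate}
\end{cor}

The first open problem of~\cite{BFG19} asks whether null cone membership is in P, or at least in $\mathrm{NP}\cap\mathrm{coNP}$. Either answer would therefore imply circuit lower bounds. Corollary~\ref{cor:hard} is consistent with the theorem of Makam and Wigderson~\cite{MW19} that the variety of singular matrix tuples is not itself a null cone.

\subsection{Techniques and organization of the paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:long} contains the main new ingredient. Near a vector on which the semisimple part of $G$ acts freely, in a quantitative sense, we double the length of a geodesic by moving into a coordinate slice that the geodesic preserves exactly. This evaluates a Euclidean convex function on the center of $G$, which we then minimize with the ellipsoid method. Section~\ref{sec:path} enlarges the group and the representation so that the freeness condition holds along a central path. Section~\ref{sec:hard} proves the hardness results, and Section~\ref{sec:conclusion} lists open problems.

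Several ingredients are borrowed. The slice is a quantitative relative of Luna's~\cite{Luna73}, and we select it by Knuth's exchange argument~\cite{Knuth85}. The short Newton steps and the regularizer follow~\cite{AGLOW18,BFG19}. Encoding spectra by flags and auxiliary general linear groups is a standard device, see~\cite{DW00,Franks18}. The square root arises as in interior-point methods~\cite{Ren88}. Exponentially varying multipliers such as the $y_k$ also drive the examples in~\cite{DM20,FR21}.

\section{Preliminaries}\label{sec:prelim}
As in~\cite{BFG19}, $G\subseteq\GL(n)$ is connected, Zariski-closed and closed under adjoints. We may assume $n\ge2$. The group $K=G\cap U(n)$ acts unitarily on $V$. Matrices carry the Frobenius norm. We write $gw$ and $Zw$ for the actions of $G$ and of its Lie algebra $\fg$. The number $N\ge1$ satisfies $\norm{Zw}\le N\norm Z\norm w$ for all $Z\in\fg$ and $w\in V$. The exponential series gives
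\begin{equation}\label{eq:series}
\norm{(e^Z-1-Z)w}\le N\norm Z\,\norm{Zw}\qquad\text{if }\norm Z\le1/N.
\end{equation}

Let $\fp$ be the space of Hermitian elements of $\fg$. Let $G'$ be the commutator subgroup, $\fg'$ its Lie algebra, and $\fp'=\fp\cap\fg'$. There is an orthogonal decomposition $\fp=\fz\oplus\fp'$ with $\fz$ central. For a polar decomposition $g=ke^S$, put $|g|=\norm S$ and let $z(g)$ be the $\fz$-component of $S$. Then $z\colon G\to\fz$ is a homomorphism that vanishes on $K$ and $G'$. The distance between $g$ and $h$ is $|gh^{-1}|$. Geodesics are the curves $e^{tS}g$ with $S\in\fp$, and gradients are taken along them. In particular, $\mu(w)\in\fp$ is defined by $\langle\mu(w),S\rangle=\langle w,Sw\rangle/\norm w^2$.

\begin{lem}[Midpoint identity]\label{lem:mid}
Let $w\in V$, $\theta\in\fz$ and $f(g)=\norm{gw}^2-\langle\theta,z(g)\rangle$. Then $f$ is convex along geodesics, and for $S\in\fp$,
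\begin{equation}\label{eq:mid}
\norm{e^Sw-w}^2=f(I)+f(e^S)-2f(e^{S/2}).
\end{equation}
The norm $\norm{e^{tS}w-w}$ is nondecreasing in $t\ge0$. If $\norm S\le1/(2N)$, then $\norm{e^Sw-w}\ge\frac34\norm{Sw}$ and
\begin{equation}\label{eq:taylor}
\norm{Sw}^2\le\norm{e^Sw}^2-\norm w^2-2\langle w,Sw\rangle\le3\norm{Sw}^2.
\end{equation}
\end{lem}
\begin{proof}
Expand $w$ in an orthonormal eigenbasis of $S$. Use $(e^s-1)^2=1+e^{2s}-2e^s$. For $|s|\le\frac12$, use $|e^s-1|\ge\frac34|s|$ and $s^2\le e^{2s}-1-2s\le3s^2$.
\end{proof}

Thus the vectors attached to two near-minimizers of $f$ are close up to $K$, however far apart the group elements are.

\begin{dfn}[Rigidity and excess]
A vector $w$ is \emph{$\sigma$-rigid} if $\norm{Zw}\ge\sigma\norm Z$ for all $Z\in\fg'$. Its \emph{excess} is $\ex(w)=\norm w^2-\inf_{g\in G'}\norm{gw}^2$.
\end{dfn}

Rigidity is invariant under $K$. A vector within distance $\rho$ of a $\sigma$-rigid vector is $(\sigma-N\rho)$-rigid.

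\section{Geometry of long steps}\label{sec:long}
Throughout this section, $w$ is $\sigma$-rigid with $0<\sigma\le1$. Put
\[
\ell=\frac{\sigma}{10^5m^2N},\qquad r=20m\ell,\qquad \eta=\frac{Nr}\sigma=\frac1{5000m},\qquad \cB=\{Z\in\fg':\norm{Zw}\le r\}.
\]
Every $Z\in\cB$ has $N\norm Z\le\eta$. By~\eqref{eq:series}, if $Z\in\cB$ and $\norm{x-w}\le\ell$, then
\begin{equation}\label{eq:near}
\norm{e^Zx-w-Zw}\le\eta\norm{Zw}+2\ell,\qquad\text{and so}\qquad\norm{e^Zx-w}\le2r.
\end{equation}

\subsection{Coordinate slices}
Given an orthonormal basis of $V$ and a set $\cI$ of indices, write $x_\cI$ for the corresponding coordinates of $x$.

\begin{lem}[Pivots]\label{lem:pivot}
For any orthonormal basis of $V$, one can find with polynomially many operations a set $\cI$ of size $\dim\fg'$ such that $\norm{Zw}\le2m\norm{(Zw)_\cI}$ for all $Z\in\fg'$.
\end{lem}
\begin{proof}
Let $Q$ be an $m\times d$ matrix whose orthonormal columns span $\fg'w$, where $d=\dim\fg'$. Choose $d$ rows greedily, each as far as possible from the span of the earlier ones. Each distance is at least $m^{-1/2}$, so $|\det Q_\cI|\ge m^{-d/2}$. If an entry of $QQ_\cI^{-1}$ exceeds $2$ in absolute value, then by Cramer's rule exchanging one row doubles $|\det Q_\cI|$. This quantity is at most $1$, so there are $O(d\log m)$ exchanges. At the end, $\norm{QQ_\cI^{-1}}\le2m$.
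\end{proof}

\begin{lem}[Trapping]\label{lem:trap}
Let $\cI$ be as in Lemma~\ref{lem:pivot}. Let $g(t)\in G'$ and $x(t)\in V$ be continuous on $[0,1]$, with $g(0)\in\exp\cB$. Suppose that for all $t$,
\[
\norm{x(t)-w}\le\ell\qquad\text{and}\qquad\norm{(g(t)x(t)-w)_\cI}\le7\ell.
\]
Then $g(t)\in\exp\cB$ for all $t$.
\end{lem}
\begin{proof}
If $g(t)=e^Z$ with $Z\in\cB$, then~\eqref{eq:near} gives $\norm{Zw}\le2m(9\ell+\eta\norm{Zw})$. Hence $\norm{Zw}<r$, and $Z$ is an interior point of $\cB$. Since $\norm Z<1$, the exponential map is a local diffeomorphism at $Z$. So the set of $t$ with $g(t)\in\exp\cB$ is open. It is also closed, because $\cB$ is compact.
\end{proof}

\subsection{Doubling a geodesic}
The next lemma starts from a geodesic that keeps $w$ almost fixed up to time $1/2$. It produces a point near the end of every geodesic with the same central part that keeps $w$ almost fixed up to time $1$. There is no restriction on $\norm S$.

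\begin{lem}[Long step]\label{lem:long}
Let $S\in\fp$ satisfy $\norm{e^{S/2}w-w}\le\ell$. With a number of operations polynomial in $n$, $m$ and $\log(2+N\norm S)$, one can compute $y\in G'$ with the following property. For every $S'\in S+\fp'$ with $\norm{e^{S'}w-w}\le\ell$, we have $e^Sye^{-S'}\in\exp\cB$.
\end{lem}
\begin{proof}
Choose $\cI$ for an orthonormal eigenbasis of $S$ on $V$. Let $w_0$ be the projection of $w$ onto the eigenspaces with eigenvalue in $[-1,1]$. If $|s|>1$, then $|e^{s/2}-1|>1/3$. If $|s|\le1$ and $0\le t\le1$, then $|e^{ts}-1|\le3|e^{s/2}-1|$. Therefore
\begin{equation}\label{eq:w0}
\norm{w_0-w}\le3\ell,\qquad\norm{e^{tS}w_0-w}\le6\ell\quad(0\le t\le1).
\end{equation}

We solve $(yw)_\cI=(w_0)_\cI$ by Newton's method, starting at $y=I$. We maintain $y\in\exp\cB$ and $\rho:=\norm{(u-w_0)_\cI}\le3\ell$, where $u=yw$. By~\eqref{eq:near}, $\norm{u-w}\le2r$. So every $Z\in\fg'$ satisfies $\norm{Zu-Zw}\le2\eta\norm{Zw}$, and hence $\norm{(Zu)_\cI}\ge\norm{Zw}/(4m)$. The square linear system
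\[
(Zu)_\cI=(w_0-u)_\cI
\]
thus has a unique solution $Z\in\fg'$. It satisfies $\norm Z\le4m\rho/\sigma$ and $\norm{Zu}\le8m\rho$. By~\eqref{eq:series}, for $0\le\tau\le1$,
\[
\norm{(e^{\tau Z}u-w_0)_\cI}\le(1-\tau)\rho+\tau^2\frac{32m^2N\rho^2}{\sigma}\le(1-\tau)\rho+\tau^2\frac{\rho^2}{6\ell}\le\rho.
\]
Lemma~\ref{lem:trap}, with $g(\tau)=e^{\tau Z}y$ and $x(\tau)=w$, shows that $e^Zy\in\exp\cB$. We replace $y$ by $e^Zy$. The new value of $\rho/(6\ell)$ is at most the square of the old one, and initially it is at most $1/2$. After $O(\log(2+N\norm S))$ iterations, $\rho\le\ell e^{-N\norm S}$.

Now let $S'$ be as in the statement. Put $g(t)=e^{tS}ye^{-tS'}$ and $x(t)=e^{tS'}w$. The central parts of $S$ and $S'$ cancel, so $g(t)\in G'$. By Lemma~\ref{lem:mid}, $\norm{x(t)-w}\le\ell$. Since $e^{tS}$ is diagonal, the $\cI$-coordinates of $g(t)x(t)=e^{tS}yw$ differ from those of $e^{tS}w_0$ by at most $e^{N\norm S}\rho\le\ell$. By~\eqref{eq:w0}, Lemma~\ref{lem:trap} applies and gives $g(1)\in\exp\cB$.
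\end{proof}

A long step loses a factor $O(m)$ in the distance to $w$. Short steps recover this loss, so it does not accumulate.

\begin{lem}[Short steps]\label{lem:short}
Suppose that $u=e^Zx$ for some $Z\in\cB$ and some $x$ with $\norm{x-w}\le\ell$ and $\ex(x)\le\ell^2$. Given $u$ and $0<\nu<1/2$, one can find $y\in G'$ with $\ex(yu)\le\nu$ in $O(\log(1/\nu))$ Newton steps.
\end{lem}
\begin{proof}
The function $\lambda\mapsto\ex(e^{\lambda Z}x)$ is nonnegative and subharmonic on $\CC$. Its mean on the circle $|\lambda|=2$ is
\[
\ex(x)+\sum_{k\ge1}\frac{4^k\norm{Z^kx}^2}{k!^2}\le\ell^2+5\norm{Zx}^2\le21r^2.
\]
The Poisson kernel at $\lambda=1$ is at most $3$, so $\ex(u)\le63r^2$.

Let $u'\in G'u$ have $\norm{u'}\le\norm u$. By~\eqref{eq:mid}, every $X\in\fp'$ with $\norm{e^Xu'}\le\norm{u'}$ satisfies
\begin{equation}\label{eq:12r}
\norm{e^Xu'-u'}\le\sqrt{2\ex(u')}\le12r.
\end{equation}
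Applying this first with $u$ in place of $u'$, we see that $u'$ is within $14r$ of $Kw$. So $u'$ is $\sigma/2$-rigid. If $\norm X=1/(2N)$, Lemma~\ref{lem:mid} then gives $\norm{e^Xu'-u'}\ge3\sigma/(16N)>12r$. By~\eqref{eq:12r} and convexity along rays, every $X\in\fp'$ with $\norm{e^Xu'}\le\norm{u'}$ lies in the open ball of radius $1/(2N)$.

Let $X_0$ minimize $2\langle u',Xu'\rangle+\norm{Xu'}^2$ over $\fp'$, and put $b=\norm{X_0u'}^2$. The minimum is $-b$, so the lower bound in~\eqref{eq:taylor} gives $\ex(u')\le b$. While $tX_0$ is in the closed ball, the upper bound gives
\[
\norm{e^{tX_0}u'}^2-\norm{u'}^2\le(3t^2-2t)b.
\]
The right side is nonpositive for $0\le t\le1/3$, so this segment never reaches the boundary of the ball. Thus $\ex(e^{X_0/3}u')\le\frac23\ex(u')$. We iterate this step from $u'=u$.
\end{proof}

\subsection{Local optimization}
\begin{prp}[Local solver]\label{prp:local}
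Let $w$ be $\sigma$-rigid, $\theta\in\fz$, $\Gamma=\ell^2/4$, and
\[
f(g)=\norm{gw}^2-\norm w^2-\langle\theta,z(g)\rangle.
\]
Suppose that $\inf f\ge-\Gamma$, and that $f(g)\le2\Gamma$ implies $|g|\le R$, where $R\ge1$. For $0<\nu<1$, one can compute $g$ with $f(g)\le\inf f+\nu$. The number of operations is polynomial in $n$, $m$ and the logarithms of $R$, $N$, $1/\sigma$, $1/\nu$ and $2+\norm w+\norm\theta$.
\end{prp}
\begin{proof}
We may assume $\nu\le\Gamma$. By~\eqref{eq:mid},
\begin{equation}\label{eq:sublevel}
f(e^S)\le2\Gamma\quad\Longrightarrow\quad\norm{e^Sw-w}\le\ell\ \text{ and }\ \ex(e^Sw)\le\ell^2.
\end{equation}
Put $\Lambda=6N(1+\norm w)^2+\norm\theta$. If $f(g)\le2\Gamma$, then $\norm{gw}\le\norm w+1$. Hence
\begin{equation}\label{eq:lip}
f(e^hg)\le f(g)+\Lambda\norm h\qquad\text{if } f(g)\le2\Gamma,\ h\in\fz,\ \norm h\le1/(2N).
\end{equation}
Define $\psi(h)=\inf\{f(g):z(g)=h\}$. This function is convex on the Euclidean space $\fz$, because $f$ is convex and $z$ is affine along geodesics.

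\emph{Evaluating $\psi$.} Given $h$ with $\norm h\le R$ and a tolerance $\nu_0\le\Gamma$, we compute $g$ with $z(g)=h$ such that
\begin{equation}\label{eq:eval}
\psi(h)\le\Gamma\quad\Longrightarrow\quad f(g)\le\psi(h)+\nu_0.
\end{equation}
Take the least $J$ with $2^{-J}R\le\Gamma/\Lambda$, and start with $S=2^{-J}h$. Repeat the following $J$ times.
\begin{enumerate}
\item Replace $S$ by $2S$, and compute $y$ by Lemma~\ref{lem:long}.
\item Apply Lemma~\ref{lem:short} to $u=e^Syw$ with tolerance $\nu_0$, obtaining $y'$.
\item Put $g=y'e^Sy$ and $S=\frac12\log(g^\dagger g)$.
\end{enumerate}
Assume $\psi(h)\le\Gamma$. We claim that $f(e^S)\le2\Gamma$, and hence $\norm S\le R$, before each round. Initially this follows from~\eqref{eq:lip}. In a round, \eqref{eq:sublevel} supplies the hypothesis of Lemma~\ref{lem:long}. After doubling, the central part $h'$ of $S$ lies on the segment from $0$ to $h$, so $\psi(h')\le\Gamma$. Hence some $S'\in h'+\fp'$ has $f(e^{S'})\le2\Gamma$. By~\eqref{eq:sublevel} and Lemma~\ref{lem:long}, $u=e^Zx$ with $Z\in\cB$ and $x=e^{S'}w$. So Lemma~\ref{lem:short} applies, and $f(g)\le\psi(h')+\nu_0\le2\Gamma$. This proves the claim and~\eqref{eq:eval}.

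We run all loops for the number of iterations that this analysis prescribes. If some step is undefined, we return $e^h$. The procedure then halts within the same bound when $\psi(h)>\Gamma$.

\emph{Minimizing $\psi$.} Consider the convex body
\[
\cK=\{(h,\xi)\in\fz\times\mathbb R:\psi(h)\le\xi\le\Gamma\}.
\]
It contains the ball of radius $\Gamma/(4\Lambda)$ about $(0,\Gamma/2)$, by~\eqref{eq:lip}. It lies in the concentric ball of radius $R+2$.

We use the following form of the ellipsoid method~\cite[\S4.3]{GLS88}. Let a convex body be given with concentric inner and outer balls. Suppose that an oracle, given a point and $\nu_0>0$, correctly asserts either that the point is within $\nu_0$ of the body, or that its $\nu_0$-ball is not contained in the body. Then, for a linear function and $\nu_1>0$, one can find a point within $\nu_1$ of the body whose value exceeds by at most $\nu_1$ the value at any point whose $\nu_1$-ball lies in the body. The oracle time is polynomial in the dimension and the bit lengths of the data, which we may round to rationals.

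We have such an oracle for $\cK$. Given $(h,\xi)$ and, without loss of generality, $\nu_0\le\Gamma$, reject if $\norm h>R$ or $\xi+\nu_0>\Gamma$. Otherwise compute $g$ as above. If $f(g)\le\xi+\nu_0$, then $(h,\xi+\nu_0)\in\cK$, and we accept. If not, then $(h,\xi)\notin\cK$ by~\eqref{eq:eval}, and we reject.

Minimize $\xi$ with $\nu_1=\nu/(22\Lambda)$. Moving the lowest point of $\cK$ a fraction $4\Lambda\nu_1/\Gamma$ of the way to $(0,\Gamma/2)$ gives a point whose $\nu_1$-ball lies in $\cK$. Its height is at most $\inf f+8\Lambda\nu_1$. By~\eqref{eq:lip}, the output $(h,\xi)$ therefore has $\psi(h)\le\inf f+11\Lambda\nu_1=\inf f+\nu/2$. A last evaluation at $h$, with tolerance $\nu/2$, finishes the proof.
\end{proof}

\section{The path-following algorithm}\label{sec:path}

\subsection{A general objective}\label{sec:objective}
Let $\iota_j$ consist of the first $j$ columns of the $n\times n$ identity matrix. Put
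\[
b_j(g)=\tfrac12\log\det(\iota_j^\dagger g^\dagger g\iota_j),
\]
and let $P_j(g)$ be the orthogonal projection onto the image of $g\iota_j$. For a unit vector $v$, numbers $a_1,\dots,a_{n-1}\ge0$ and $\zeta\in\fz$, define
\[
\Phi(g)=\log\norm{gv}+\sum_ja_jb_j(g)+\langle\zeta,z(g)\rangle,\qquad\delta=\min\{1,a_1,\dots,a_{n-1}\}.
\]
Writing $\pr$ for the orthogonal projection onto $\fp$, we have
\begin{equation}\label{eq:gradPhi}
\nabla\Phi(g)=\mu(gv)+\pr\sum_ja_jP_j(g)+\zeta.
\end{equation}

For $G=\GL(n)$ and a target $p$, take $a_j=p_{n-j}-p_{n-j+1}$ and $\zeta=-p_1I$. Then $\Phi$ is the shifted objective $F_{v,p}$ of~\cite[\S3.6]{BFG19}, and $\log\capa_p(v)=\inf\Phi$. The matrix $-\sum a_jP_j(g)-\zeta$ has spectrum $p$, so
\begin{equation}\label{eq:spec}
\norm{\spec\mu(gv)-p}\le\norm{\nabla\Phi(g)}.
\end{equation}
For a block diagonal product of general linear groups we do this in each block. At a block boundary, $b_j$ is a linear function of $z(g)$. There we take $a_j=1$. We choose $\zeta$ so that the determinant of each block has the correct exponent. In all cases $\delta=\delta(p)$.

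In this section, $\poly$ denotes a quantity at least $1$ that is given by a fixed polynomial in $n$, $m$, $N$, $\max a_j$ and $\norm\zeta$. It may change from line to line, and $\tO$ hides such factors.

\begin{thm}[General version of Theorems~\ref{thm:zero} and~\ref{thm:p}]\label{thm:general}
Suppose that $\inf\Phi\ge-C$, where $C\ge1$ is given.
\begin{enumerate}
\item With $\tO(\sqrt{C/(\eps+\delta)})$ operations one can find $g$ with $\norm{\nabla\Phi(g)}\le\eps$.
\item Let $D\ge1$ be given, and suppose that some $g_\star$ has $|g_\star|\le D$ and $\Phi(g_\star)\le\inf\Phi+\eps$. With $\tO(\sqrt{\min\{D,C/\delta\}})$ operations one can find $g$ with $\Phi(g)\le\inf\Phi+2\eps$.
\end{enumerate}
\end{thm}

\subsection{A rigid central path}
We enlarge the group and the representation to
\[
\hat G=G\times\CC^*\times\CC^*\times\prod_{j<n}\GL(j),\qquad\hat V=V\oplus\Mat(n)^2\oplus\bigoplus_{j<n}\Mat(n,j).
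\]
An element $\hat g=(g,\alpha,\beta,(g_j))$ acts by
\[
\hat g\,(x,Y_+,Y_-,(Y_j))=(\alpha\,gx,\ \beta gY_+,\ \beta Y_-g^{-1},\ (gY_jg_j^T)).
\]
We may take $\hat N=N+1$. Define
\[
A=\sqrt{N+1}\,I,\qquad B=\Bigl(A^2+\mu(v)+\sum_jP_j(I)\Bigr)^{1/2},\qquad M=\norm A^2+\norm B^2,
\]
and $\hat v=(v,A,B,(\iota_j))$. Since $\norm{\mu(v)}\le N$, we have $A,B\succeq I$. For $0\le t\le1$, put $a_j(t)=1-t+ta_j$ and
\[
f_t(\hat g)=\norm{\hat g\hat v}^2-2\log|\alpha|-2(1-t)M\log|\beta|-2\sum_ja_j(t)\log|\det g_j|+2t\langle\zeta,z(g)\rangle.
\]
This has the form treated in Lemma~\ref{lem:mid}, and it is affine in $t$. If $\hat g\hat v=(x,Y_+,Y_-,(Y_j))$, then the components of $\frac12\nabla f_t(\hat g)$ are
\begin{equation}\label{eq:gradf}
\begin{gathered}
\norm x^2\mu(x)+\pr\Bigl(Y_+Y_+^\dagger-Y_-^\dagger Y_-+\sum_jY_jY_j^\dagger\Bigr)+t\zeta,\\
\norm x^2-1,\qquad\norm{Y_+}^2+\norm{Y_-}^2-(1-t)M,\qquad(Y_j^\dagger Y_j)^T-a_j(t)I.
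\end{gathered}
\end{equation}
By the choice of $B$, they all vanish for $t=0$ at the identity. So the identity minimizes $f_0$.

Put $\chi(x)=x-x\log x$. The infimum of $f_t$ over $\alpha$, $\beta$ and the $g_j$ is $2\Phi_t(g)+c(t)$, where $\Phi_t=(1-t)\Phi_0+t\Phi$ and
\begin{align*}
\Phi_0(g)&=\log\norm{gv}+\frac M2\log\frac{\norm{gA}^2+\norm{Bg^{-1}}^2}M+\sum_jb_j(g),\\
c(t)&=1+M\chi(1-t)+\sum_jj\,\chi(a_j(t)).
\end{align*}
In particular $\Phi_0\ge\Phi_0(I)=0$. The function $\varphi(t)=\inf f_t$ satisfies
\begin{equation}\label{eq:phi}
\varphi(t)=2\inf\Phi_t+c(t),\qquad|c(t)-c(1)|\le\poly\cdot(1-t)\log\frac2{1-t}.
\end{equation}
It is concave, and $\varphi(t)\le f_t(I)=\varphi(0)$. We set $\varphi(t)=\varphi(0)$ for $t<0$. Then $\varphi$ is concave and nonincreasing on $(-\infty,1]$, and
\begin{equation}\label{eq:range}
\varphi(0)-\varphi(1)\le\poly\cdot C.
\end{equation}

\begin{lem}[Properties of the path]\label{lem:path}
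Let $0\le t<1$.
\begin{enumerate}
\item If $f_t(\hat g)\le\varphi(0)+1$, then $|\hat g|\le R_t:=\poly\cdot C/(1-t)$. In particular, $f_t$ has a minimizer.
\item If $\hat g$ minimizes $f_t$, then $\hat g\hat v$ is $\sqrt{\max\{\delta,1-t\}}/(4n)$-rigid and has norm at most $\poly$.
\item If $f_t(\hat g)\le\varphi(t)+\nu$ with $\nu\le1$, then $\hat g\hat v$ is within $\sqrt\nu$ of a vector as in part~2. Moreover,
\[
\norm{\nabla f_t(\hat g)}\le\poly\cdot\sqrt\nu,\qquad\norm{\nabla\Phi(g)}\le\poly\cdot(1-t+\sqrt\nu),\qquad\Phi_t(g)\le\inf\Phi_t+\nu.
\]
\end{enumerate}
\end{lem}
\begin{proof}
1. From $f_t=(1-t)f_0+tf_1$ and~\eqref{eq:range} we get $f_0(\hat g)-\varphi(0)\le\poly\cdot C/(1-t)$. It remains to show that $f_0$ grows linearly. For $Z=(X,\alpha,\beta,(X_j))\in\hat\fp$,
\[
Z\hat v=\bigl((\alpha+X)v,\ (\beta+X)A,\ B(\beta-X),\ (X\iota_j+\iota_jX_j^T)\bigr).
\]
Since $A,B\succeq I$, the two middle components bound $\norm X$ and $|\beta|$. The others then bound $|\alpha|$ and $\norm{X_j}$. So $\norm Z\le\poly\cdot\norm{Z\hat v}$. By~\eqref{eq:taylor} and convexity, $f_0(e^Z)-\varphi(0)\ge\norm Z/\poly$ whenever $\norm Z\ge1/(2\hat N)$.

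2. Let $\hat w=\hat g\hat v$. The vanishing of~\eqref{eq:gradf} bounds $\norm{\hat w}$. It also shows that $Y_j=\sqrt{a_j(t)}\,U_j$ for isometries $U_j$. Their images are those of the $g\iota_j$, so they form a flag. Use an orthonormal basis of $\CC^n$ adapted to this flag.

Let $Z=(X,0,0,(X_j))\in\hat\fp'$. All of $X$ and the $X_j$ are traceless. Put $e_j=\norm{XU_j+U_jX_j^T}$ and $E=\sum_je_j^2$. Then
\[
e_j^2=\sum_{i>j\ge k}|X_{ik}|^2+\norm{U_j^\dagger XU_j+X_j^T}^2.
\]
It follows that
\[
\sum_{i>j}|X_{ij}|^2\le e_j^2,\qquad|X_{11}+\dots+X_{jj}|\le\sqrt n\,e_j,\qquad\norm{X_j}\le e_j+\norm X.
\]
Hence $\norm X^2\le(4n+2)E$ and $\norm Z^2\le16n^2E$. Since $a_j(t)\ge\max\{\delta,1-t\}$, this is the claimed bound for Hermitian $Z$. For $Z_1,Z_2\in\hat\fp'$,
\[
\norm{(Z_1+iZ_2)\hat w}^2=\norm{Z_1\hat w}^2+\norm{Z_2\hat w}^2+\langle\hat w,i[Z_1,Z_2]\hat w\rangle.
\]
The last term vanishes, because $i[Z_1,Z_2]\in\hat\fp'$ and $\nabla f_t(\hat g)=0$. So the bound holds on all of $\hat\fg'$.

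3. Write $\hat g=ke^S\hat g_*$ with $\hat g_*$ a minimizer. Then $k\hat g_*$ is a minimizer, and $\norm{\hat g\hat v-k\hat g_*\hat v}^2\le\nu$ by~\eqref{eq:mid}. The expressions~\eqref{eq:gradf} are quadratic polynomials in the vector, which gives the bound on $\nabla f_t$. Next,
\[
\norm{Y_jY_j^\dagger-a_j(t)P_j(g)}=\norm{Y_j^\dagger Y_j-a_j(t)I},\qquad\norm{Y_+}^2+\norm{Y_-}^2\le(1-t)M+\poly\cdot\sqrt\nu.
\]
Comparing~\eqref{eq:gradf} with~\eqref{eq:gradPhi} now bounds $\nabla\Phi$. The last claim follows from~\eqref{eq:phi} and $f_t(\hat g)\ge2\Phi_t(g)+c(t)$.
\end{proof}

\subsection{The algorithm and its analysis}
Put $\sigma_k=\sqrt{\delta+2^{-k}}/(16n)$. Let $\Gamma_k=(\delta+2^{-k})/\poly$ be the number $\Gamma$ of Proposition~\ref{prp:local} for $\hat V$ and $\sigma_k$.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Algorithm 1: Path following with long steps.}

\textbf{Input:} $v$, $(a_j)$, $\zeta$, $C$, a number of phases $J\ge1$, and a tolerance $0<\nu\le\Gamma_J/4$.

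\textbf{Output:} An element $g\in G$.

\begin{enumerate}
\item Set $\hat g=I$, $T=1-2^{-J}$ and $R=R_T$.
\item For $k=0,\dots,J-1$, call \textsc{Advance}$(1-2^{-k},2^{-k-1})$.
\item Return the $G$-component of $\hat g$.
\end{enumerate}

\textsc{Advance}$(t,s)$, in phase $k$:
\begin{enumerate}
\item Run the local solver for $f_{t+s}$ at $w=\hat g\hat v$, with rigidity $\sigma_k$, radius $2R$ and accuracy $\nu^2/(\poly\cdot R^2)$. Stop it after the number of operations in Proposition~\ref{prp:local}.
\item If it yields a point $\hat g'$ with $f_{t+s}(\hat g')\le\varphi(0)+1$ and $\norm{\nabla f_{t+s}(\hat g')}\le\nu/(2R)$, set $\hat g=\hat g'$.
\item Otherwise the attempt \emph{fails}. Call \textsc{Advance}$(t,s/2)$ and then \textsc{Advance}$(t+s/2,s/2)$.
\end{enumerate}
}}
\medskip

\begin{prp}[Number of attempts]\label{prp:count}
Algorithm~1 ends with $f_T(\hat g)\le\varphi(T)+\nu$. Phase $k$ makes $O(1+\sqrt{W_k/\Gamma_k})$ attempts, where $W_k=\varphi(1-2^{-k-1})-\varphi(1)$.
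\end{prp}
\begin{proof}
An accepted point is within distance $2R$ of a minimizer, by Lemma~\ref{lem:path}(1). By convexity it is $\nu$-optimal for $f_{t+s}$. So $\hat g$ is $\nu$-optimal for $f_t$ at the start of every call \textsc{Advance}$(t,s)$. By Lemma~\ref{lem:path}(2) and~(3), the vector $\hat g\hat v$ is then $(2\sigma_k-\hat N\sqrt\nu)$-rigid, and hence $\sigma_k$-rigid.

Put $\mathcal E(t,s)=2\varphi(t)-\varphi(t-s)-\varphi(t+s)\ge0$. We claim that the attempt succeeds if $\mathcal E(t,s)\le\Gamma_k/2$. If $t>0$, then $t\ge s$, because $t$ is a multiple of $s$. Thus
\[
f_{t+s}(\hat g)=2f_t(\hat g)-f_{t-s}(\hat g)\le\varphi(t+s)+\mathcal E(t,s)+2\nu\le\varphi(t+s)+\Gamma_k.
\]
If $t=0$, then $\hat g=I$ and $f_s(I)=\varphi(s)+\mathcal E(0,s)$, so the same bound holds. Every point with $f_{t+s}\le f_{t+s}(\hat g)+2\Gamma_k$ is within distance $2R$ of $\hat g$, by Lemma~\ref{lem:path}(1). So Proposition~\ref{prp:local} applies. Its output passes the test by Lemma~\ref{lem:path}(3), which proves the claim.

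Let $t_*=1-2^{-k-1}$ be the end of phase $k$. At recursion depth $i$ there are $2^i$ possible intervals $[t,t+s]$, with $s=2^{-k-1-i}$. Summing over them, telescoping, and using that $\varphi$ is nonincreasing and concave, we get
\[
\sum_t\mathcal E(t,s)\le\varphi(t_*-s)-\varphi(t_*)\le s\,\frac{\varphi(t_*)-\varphi(1)}{1-t_*}=2^{-i}W_k.
\]
So at most $\min\{2^i,2^{1-i}W_k/\Gamma_k\}$ attempts fail at depth $i$. In particular, the recursion is finite. The sum over $i$ is $O(\sqrt{W_k/\Gamma_k})$, and each failure causes two further attempts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
In both parts we take $\nu=\min\{\Gamma_J/4,\eps^2/\poly\}$. The number $J$ will be logarithmic, so each attempt costs $\tO(1)$ operations.

1. Take the least $J$ with $2^{-J}\le\eps/\poly$. Lemma~\ref{lem:path}(3) gives $\norm{\nabla\Phi(g)}\le\eps$. In every phase, $W_k\le\poly\cdot C$ by~\eqref{eq:range}, and $\Gamma_k\ge(\delta+\eps)/\poly$. Now apply Proposition~\ref{prp:count}.

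2. The gradients of $\Phi$ and $\Phi_0$ are bounded by $\poly$. So $|\Phi(g_\star)|$ and $\Phi_0(g_\star)$ are at most $\poly\cdot D$. Take the least $J$ with $2^{-J}\le\eps/(\poly\cdot D)$. The output satisfies $\Phi_T(g)\le\Phi_T(g_\star)+\nu$. Since $\Phi_0\ge0$,
\[
T\bigl(\Phi(g)-\Phi(g_\star)\bigr)\le(1-T)\Phi_0(g_\star)+\nu\le\eps/2.
\]
As $T\ge1/2$, the accuracy claim follows. For $t\le T$ we have $\eps\le\poly\cdot D(1-t)$. Evaluating $\Phi_t$ at $g_\star$ in~\eqref{eq:phi} therefore gives
\[
\varphi(t)-\varphi(1)\le2\eps+\poly\cdot(1-t)(D+J)\le\poly\cdot(1-t)(D+J).
\]
Hence $W_k/\Gamma_k\le\poly\cdot(D+J)$. Also $W_k/\Gamma_k\le\poly\cdot C/\delta$ by~\eqref{eq:range}. Proposition~\ref{prp:count} completes the proof.
\end{proof}

\subsection{Application to scaling and moment polytopes}
\begin{proof}[Proof of Theorems~\ref{thm:zero} and~\ref{thm:p}]
For Theorem~\ref{thm:zero}, apply Theorem~\ref{thm:general} with $a_j=0$ and $\zeta=0$. For its last sentence, we use the condition bound of~\cite[\S5.2]{BFG19}. It provides an $\eps$-approximate minimizer with
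\[
\norm{g_\star}^2+\norm{g_\star^{-1}}^2\le2n\bigl(e^{2C}/2\eps\bigr)^{1/\gamma}.
\]
So we may take $D=\tO(C/\gamma)$.

For Theorem~\ref{thm:p}, use the objective of Section~\ref{sec:objective} and~\eqref{eq:spec}. Since $\capa_p(v)>0$ implies $\norm p\le N$, the $a_j$ and $\norm\zeta$ are polynomially bounded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:membership}]
We use the following facts from~\cite[\S\S1.6, 7.4, 8.2, 8.3]{BFG19}. After a normalization, $N\le L^{O(1)}$. The Lie algebra action and the invariant inner product are efficiently computable. There is an explicit $\eps$ with $\log(1/\eps)\le L^{O(1)}$ such that $p\in\Delta(v)$ whenever $\Delta(v)$ has a point within $\eps$ of $p$. Finally, if $p\in\Delta(v)$ and $g_0$ is a suitable random integer matrix with entries of polynomial bit length, then with probability at least $1/2$ it is invertible and
\[
\log\bigl(\norm{g_0v}/\capa_p(g_0v)\bigr)\le C
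\]
for an explicit $C\le L^{O(1)}$.

Reject if $\norm p>N$. Otherwise run the algorithm of Theorem~\ref{thm:p} on $g_0v/\norm{g_0v}$ for the stated number of operations. Accept if it returns a point whose spectrum is within $\eps$ of $p$. This never accepts $p\notin\Delta(v)$, and it accepts $p\in\Delta(v)$ with probability at least $1/2$.
\end{proof}

\section{Capacities and arithmetic circuits}\label{sec:hard}
We turn each gate of a program into a small tensor. Contracting these tensors along the unfolded program gives an invariant, which bounds the capacity from below. We then show that this bound is exact.

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
Let the gates compute $x_1=1$ and $x_k=x_i\circ x_j$ for $2\le k\le s$, where $i,j<k$ depend on $k$ and $\circ\in\{+,-,\times\}$. The output is $q=x_s$. We delete gates that do not feed into it. Let $y_k$ be the number of directed paths from gate $k$ to gate $s$, and put $y_{s+1}=1$. Unfolding the program gives a binary tree with $y_1$ leaves. So
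\begin{equation}\label{eq:leaves}
y_1=1+\sum_{k=2}^sy_k,\qquad Y=2y_1\le2^s.
\end{equation}

\emph{Construction.} Let $n=2s+1$ and $\CC^n=\CC e_0\oplus E_1\oplus\dots\oplus E_s$, with $E_k=\CC^2$. Put $\xi_k=(1,x_k)\in E_k$. For $k\ge2$, define $T_k\colon E_i\otimes E_j\to E_k$ by
\[
T_k(u\otimes u')=(u_0u_0',\ u_1u_0'\pm u_0u_1')\qquad\text{or}\qquad T_k(u\otimes u')=(u_0u_0',\ u_1u_1'),
\]
according as the gate is $\pm$ or $\times$. Extend it by zero to $\CC^n\otimes\CC^n$. Then $T_k(\xi_i\otimes\xi_j)=\xi_k$. Let $\phi$ be the second coordinate function of $E_s$, so that $\phi(\xi_s)=q$. Define operators on $\CC^n\otimes\CC^n$ by
\[
X_1=\xi_1e_0^\dagger\otimes e_0e_0^\dagger,\qquad X_k(\cdot)=T_k(\cdot)\otimes e_0\quad(2\le k\le s),\qquad X_{s+1}=e_0\phi\otimes e_0e_0^\dagger.
\]
Their entries lie in $\{0,\pm1\}$.

\emph{Lower bound.} For $g\in\GL(n)$, write $g\cdot T_k=gT_k(g\otimes g)^{-1}$. Then $\norm{g\xi_k}\le\norm{g\cdot T_k}\norm{g\xi_i}\norm{g\xi_j}$. Applying this along the tree gives
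\[
|q|\le\norm{\phi g^{-1}}\,\norm{g\xi_1}^{y_1}\prod_{k=2}^s\norm{g\cdot T_k}^{y_k}.
\]
By~\eqref{eq:leaves}, the product $\prod_{k=1}^{s+1}\norm{g\cdot X_k}^{y_k}$ equals the right side times $(\norm{ge_0}\norm{e_0^\dagger g^{-1}})^{2y_1+1}$. This factor is at least $1$. The weighted AM--GM inequality now yields
\[
\sum_k\norm{g\cdot X_k}^2\ge Y\prod_k\Bigl(\frac{\norm{g\cdot X_k}^2}{y_k}\Bigr)^{y_k/Y}\ge Y\Bigl(q^2\Big/\prod_ky_k^{y_k}\Bigr)^{1/Y}.
\]

\emph{Upper bound.} Fix $\tau>0$. Put $c_1=\sqrt{\tau y_1}$ and $c_k=c_ic_j\sqrt{\tau y_k}$, so that $c_s^2=\tau^{Y-1}\prod_ky_k^{y_k}$. Let $g$ fix $e_0$. On $E_k$, let it multiply $\xi_k$ by $c_k/\norm{\xi_k}$ and the orthogonal line by $\lambda^{s+1-k}$. We let $\lambda\to\infty$.

Take orthonormal bases of the $E_k$ adapted to these lines. The map $g\cdot T_k$ sends the normalized tensor $\xi_i\otimes\xi_j$ to a vector of norm $c_k/(c_ic_j)$. Since $i,j<k$, it sends the other three basis tensors to vectors of norm $O(1/\lambda)$. Thus $\norm{g\cdot X_k}^2\to\tau y_k$ for $2\le k\le s$. Likewise $\norm{g\cdot X_1}^2=\tau y_1$ and $\norm{g\cdot X_{s+1}}^2\to q^2/c_s^2$. Hence
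\[
\capa(X)^2\le(Y-1)\tau+\frac{q^2}{\tau^{Y-1}\prod_ky_k^{y_k}}.
\]
The infimum over $\tau>0$ equals the lower bound, also when $q=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hard}]
1. By Theorem~\ref{thm:circuit}, $X$ is in the null cone if and only if $q=0$. There is a polynomial time many-one reduction from PIT to testing $q=0$~\cite{ABKM09}. Kabanets and Impagliazzo~\cite{KI04} proved that the stated lower bound follows if the set of circuits computing the zero polynomial is in NP, or even in NSUBEXP.

2. Suppose $q\neq0$. By Theorem~\ref{thm:circuit}, approximating $\log\capa(X)$ to within $2^{-s}/100$ determines $\log|q|$ to within $1/50$. So the hypothesis lets us approximate $\log|q|$ in polynomial time for any program with nonzero output.

Let $q_0$ be an instance of PosSLP. The number $q=2q_0-1$ is odd, and it is positive exactly when $q_0$ is. From an approximation of $\log|q|$, find an integer $b\ge1$ with $|q|\le2^b\le4|q|$. Since $b$ has $O(s)$ bits, the odd numbers $q\pm2^b$ have programs of size $O(s)$. The ratio $|q+2^b|/|q-2^b|$ is at least $5/3$ if $q>0$, and at most $3/5$ if $q<0$. Two more approximations decide which case holds.
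\end{proof}

\section{Conclusion}\label{sec:conclusion}
The distance to the optimum is not a lower bound on the number of operations in non-commutative optimization. Its square root always suffices, and for well-separated target spectra polynomially many operations suffice. In the bit model, a polynomial algorithm for the capacity of general actions would put PosSLP in P. We have not settled the general problem in the unit-cost model, and we close with this and two related questions.
\begin{enumerate}
\item Can norm minimization be solved with polynomially many unit-cost operations for every action? This would follow if the bound in Theorem~\ref{thm:general}(2) could be made polynomial in $\log D$. Our hardness results do not rule it out.
\item Can Corollary~\ref{cor:membership} be achieved in the bit model? The instances of Theorem~\ref{thm:circuit} have target $p=0$, so they are no obstacle.
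\item Does Corollary~\ref{cor:hard} hold for the action of $\SL(n)^3$ on $3$-tensors?
\end{enumerate}

\end{document}
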